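\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}

\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\sX}{{\mathscr X}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\HHom}{\underline{\operatorname{Hom}}}
\newcommand{\EEnd}{\underline{\operatorname{End}}}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{ex}[subsubsection]{Example}
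\numberwithin{equation}{section}

\begin{document}
\title{A Bernoulli shift in the category of isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a general projective curve of genus at least $2$ over a large enough finite field of odd characteristic, we construct a Cantor set of rank $2$ isocrystals on which the Frobenius pullback acts, up to quadratic twists, as a full shift. It follows that Litt's finiteness and discreteness theorems for arithmetic $\ell$-adic local systems fail for isocrystals.

On the projective line with four general marked points, the periodic points of the shift account for all irreducible arithmetic rank $2$ local systems with unipotent local monodromy. We obtain a reciprocity law at $p$ for their trace fields, and we solve Dwork's accessory parameter problem in this case.
\end{abstract}

\keywords{Isocrystal, Frobenius pullback, oper, accessory parameter, trace field}
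\subjclass[2020]{Primary 14F30; Secondary 12H25, 14H60}

\maketitle

\section{Introduction}

In this article $p$ is an odd prime, $k$ is a finite field of characteristic $p$, $W:=W(k)$, and $K:=W[1/p]$.

\subsection{A theorem of Litt}
Let $X$ be a smooth projective geometrically connected curve over $k$, and let $\ell\ne p$ be a prime. An $\ell$-adic local system on $X\otimes\bar k$ is called \emph{arithmetic} if its isomorphism class has finite orbit under Frobenius. Litt \cite{Li} proved that such local systems are scarce. In each rank, only finitely many semisimple arithmetic local systems are defined over a given finite extension of $\BQ_\ell$. Moreover, the semisimple arithmetic local systems have no $\ell$-adic limit points.

The crystalline counterpart of the category of local systems on $X\otimes\bar k$ is the category $\Isoc(X)$ of isocrystals, which is Tannakian over $K$ (see \cite[\S 3.3]{Dr}). The absolute Frobenius $F$ acts on it by pullback. We say that an isocrystal $E$ is \emph{periodic} if $(F^n)^*E\cong E$ for some $n>0$. By Abe's theorem \cite{Ab}, absolutely irreducible periodic isocrystals come from cusp forms, as do irreducible arithmetic local systems. One might therefore expect them to be equally scarce.

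\subsection{The crystalline situation}
We show that they are not. Theorem~\ref{t:shift} attaches to $X$ a finite set $S$, and to each sequence $s\in S^{\BZ}$ an absolutely irreducible isocrystal of rank $2$, defined up to a quadratic twist. The isocrystal determines $s$ and depends on it continuously, and $F^*$ corresponds to the shift of sequences. In the language of dynamics, $F^*$ has a Smale horseshoe.

If $X$ is a general curve of genus $g\ge2$ and $k$ is large enough, then $|S|\ge p^{g-1}$. So \emph{$\Isoc(X)$ contains infinitely many periodic objects of rank $2$ with Tannaka group $SL_2$, each of which is a $p$-adic limit of the others} (Theorem~\ref{t:projective}).

\subsection{The projective line with four marked points}
The construction also works for curves with marked points. It is most effective for $\BP^1$ with marked points $0,1,\lambda,\infty$. Here we assume that $\lambda$ is \emph{good over $k$}, which means that an explicit $p\times p$ matrix has $p$ distinct eigenvalues in $k$ (see \S\ref{ss:Heun}). All but finitely many $\lambda\in\bar\BF_p$ are good over some finite field. For good $\lambda$ one has $|S|=p$.

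\subsubsection{The result on local systems}
Let $q:=|k|$ and let $\BF_Q$ be a finite extension of $k$. Consider geometrically irreducible rank $2$ local systems on $\BP^1_{\BF_Q}\setminus\{0,1,\lambda,\infty\}$ with unipotent local monodromy and determinant $\bar\BQ_\ell(-1)$. According to Theorem~\ref{t:local systems}, \emph{all} of them come from periodic points of the shift. As a consequence, $p$ is unramified in the number field generated by the Frobenius traces $a_x$ of such a local system, and at every place above $p$ one has
\begin{equation}\label{e:reciprocity}
\sigma_q(a_x)=a_{x^q}\,,
\end{equation}
where $\sigma_q$ is the $q$-Frobenius of the completion.

\subsubsection{Dwork's accessory parameter problem}
Now take $\lambda\in W$ with good reduction over $k$, and consider the equation
\begin{equation}\label{e:Heun}
\bigl(x(x-1)(x-\lambda)y'\bigr)'+(x-B)y=0 .
\end{equation}
It has a unique power series solution $y_B$ with $y_B(0)=1$. The problem, which goes back to Dwork (see \cite{Dw,Be}), is to find all $B\in\BC_p$ such that $y_B$ converges in the open unit disc. Theorem~\ref{t:Dwork} gives the answer: these $B$ lie in $W$, and they form a Cantor set isometric to $\BZ_p$ with the metric $|m-m'|^2$.

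\subsection{Relation to earlier work}
The elements of $S$ are Mochizuki's ordinary nilpotent indigenous bundles \cite{Mo1}. The operation $\Phi$ of \S\ref{ss:Phi} is his renormalized Frobenius pullback, and constant sequences give his canonical lifts. Lemma~\ref{l:curve} and Proposition~\ref{p:variation} are essentially contained in \cite[Ch.~III]{Mo1}; we prove them because we need the exact powers of $p$. Periodic versions of his theory were developed in \cite{Mo2} and, in terms of Higgs--de Rham flows, in \cite{LSYZ}. In the present article the indigenous bundle is chosen freely at each step, and the lift of the curve changes from one step to the next.

The idea of viewing arithmetic local systems as periodic points of a dynamical system is due to Kontsevich \cite{Ko}, who singled out the case of four points, and to Deligne \cite{De}, who proposed to use a space of $p$-adic connections. Moduli of isocrystals were constructed in \cite{OS}, and a fixed point formula for them is proved in \cite{Lef}. Lemma~\ref{l:backward} is a quantitative form of the injectivity of $F^*$, a property used in \cite{EG}. The interpolation argument of \S\ref{sss:interpolation} is in the spirit of \cite{Bh}.

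\begin{rem}
We do not treat $p=2$ or the exceptional values of $\lambda$, and Theorem~\ref{t:projective} is proved only for general curves. Outside the case of four points, we do not claim that the shift accounts for all periodic isocrystals. Note also that Theorem~\ref{t:projective} concerns the field of definition of an isocrystal. The Frobenius traces of our isocrystals lie in unramified extensions of $K$, whose degree may grow with the period.
\end{rem}

\section{Opers and the Frobenius pullback}\label{s:shift}

\subsection{A class of crystals}

\subsubsection{Notation}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and let $D\subset X(k)$ be a set of $r$ points. We assume that $r$ is even and $2g-2+r>0$. Put $\omega:=\Omega^1_X(\log D)$, $\tau:=\omega^{-1}$, and $W_n:=W/p^nW$.

A \emph{lift} is a smooth lift of the pair $(X,D)$ to $W_n$, or a formal lift to $W$. Since $H^0(X,\tau)=0$, lifts have no automorphisms. The extensions of a lift from $W_n$ to $W_{n+1}$ form a torsor under $H^1(X,\tau)$.

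A \emph{crystal} is a locally free crystal of finite rank on the logarithmic crystalline site of $(X,D)$ over $W_n$ or $W$, see \cite[\S 6]{Ka}. On any lift it is given by a vector bundle with a logarithmic connection whose reduction has nilpotent $p$-curvature. If $D=\emptyset$ and $E$ is a crystal over $W$, then $E\otimes\BQ\in\Isoc(X)$.

A \emph{chart} of a lift is an affine \'etale neighborhood with an \'etale coordinate $t$ whose divisor is the preimage of $D$. We write $\partial:=t\,d/dt$. Suppose that $\varphi,\varphi'$ are logarithmic morphisms to a chart which agree modulo $p$. Write $\varphi'^*t=\exp(pw)\,\varphi^*t$. Then the identification $\varphi'^*E=\varphi^*E$ for a crystal $E$ is given by
\begin{equation}\label{e:Taylor}
\varphi'^*e=\sum_{j\ge0}\frac{(pw)^j}{j!}\,\varphi^*(\nabla_\partial^{\,j}e).
\end{equation}

\subsubsection{Opers}\label{sss:opers}
Let $Y$ be a lift (possibly $Y=X$). An \emph{oper} on $Y$ is a rank $2$ bundle $E$ with a logarithmic connection such that

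(a) $\det E$ is trivial as a bundle with connection, and the residues have determinant $0$;

(b) for some line subbundle $L\subset E$, the Kodaira--Spencer map $\tau\to\HHom(L,E/L)$ is an isomorphism.

\noindent Then $L^{\otimes 2}\cong\omega$, so $\deg L>0$ and $L$ is determined by $E$.

A line bundle $\eta\in\Pic(X)[2]$ comes from an \'etale $\mu_2$-torsor. So it defines a crystal, and $F^*\eta\cong\eta$. We call $E\otimes\eta$ a \emph{twist} of $E$, and we write $E\sim E'$ if $E'$ is isomorphic to a twist of $E$.

We assume that $\omega$ has a square root. Then the opers on $Y$, taken up to twist, form a torsor under $H^0(Y,\omega^{\otimes2}(-D))$, and they extend to every thicker lift, see \cite[Ch.~I, \S 2]{Mo1}. (The obstructions lie in $H^1(X,\omega^{\otimes2}(-D))=0$.)

Fix a horizontal trivialization of $\det E$. On a small enough chart, $L$ has a generator $e_1$, unique up to sign, such that $e_1\wedge\nabla_\partial e_1=1$. Put $e_2:=\nabla_\partial e_1$. Then
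\[
\nabla_\partial e_2=ue_1 ,
\]
where $u$ vanishes on $D$. We call $(t,e_1,e_2)$ a \emph{frame}. If $(t',e_1',e_2')$ is another frame, then
\begin{equation}\label{e:frames}
e_1'=ae_1,\qquad e_2'=a^{-1}e_2+a^{-2}\partial(a)e_1,\qquad\mbox{where } a^2=\frac{dt'/t'}{dt/t}\,.
\end{equation}

\begin{lem}\label{l:stable}
(i) A nonzero horizontal map between opers on $X$ is an isomorphism.

(ii) Let $E$ be an oper on a lift to $W$. Then each $\Sym^mE$ is irreducible on the geometric generic fiber.
\end{lem}

\begin{proof}
(i) A horizontal line subsheaf of an oper is not contained in $L$. So it embeds into $L^{-1}$ and has negative degree. It follows that horizontal quotient line bundles have positive degree. Hence there are no horizontal maps of rank $1$. A map of rank $2$ has nonzero constant determinant.

(ii) The bundle $\Sym^mE$ has a filtration with quotients $L^m,L^{m-2},\ldots,L^{-m}$. In characteristic $0$ the connection identifies each quotient but the last with the next one tensored by $\omega$. So the associated graded of a horizontal subbundle of rank $\rho$ lies in the last $\rho$ quotients. If $0<\rho\le m$, its degree is negative. But the degree is $0$ because the residues are nilpotent.
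\end{proof}

\subsubsection{The sets $\cM_n$}
Let $\cM_n$ be the set of twist classes of rank $2$ crystals over $W_n$ which satisfy (a) and whose reduction modulo $p$ is an oper on $X$. Let $\cM$ be the analogous set over $W$. For an oper $P$ on $X$, let
\[
\pi:\EEnd P\to\HHom(L,P/L)=\tau
\]
be the projection.

\begin{lem}\label{l:curve}
(i) For each $E\in\cM_n$ there is a unique lift $c(E)$ to $W_n$ on which $E$ is an oper.

(ii) Let $E\in\cM_{n+1}$ have reduction $P$. Let $E'$ be obtained by regluing $E$ along a cocycle $1+p^n\xi_{\alpha\beta}$, where the $\xi_{\alpha\beta}$ are horizontal traceless sections of $\EEnd P$. Then $c(E')-c(E)\in H^1(X,\tau)$ is the class of $\pm\pi(\xi_{\alpha\beta})$.
\end{lem}

Here and below, the sign $\pm$ depends only on conventions.

\begin{proof}
Let $E\in\cM_{n+1}$, and suppose that the lift $Y$ and the line subbundle $L$ have been found modulo $p^n$. Locally the pair $(Y,L)$ extends to $W_{n+1}$. For a fixed extension of $Y$, the extensions of $L$ form a torsor under $\HHom(L,P/L)$. By \eqref{e:Taylor}, the automorphism $1+p^nv$ of the extension of $Y$ acts on $E$ as $1+p^n\nabla_v$, so it translates this torsor by the Kodaira--Spencer image of $v$. Therefore any two local extensions of $(Y,L)$ are uniquely isomorphic, and they glue. This proves (i) by induction.

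In (ii), the restrictions of the pair constructed for $E$ are local solutions for $E'$. On overlaps their line subbundles differ by $\pi(\xi_{\alpha\beta})$. So these local solutions are glued by the automorphisms $1\pm p^n\pi(\xi_{\alpha\beta})$.
\end{proof}

Thus an element of $\cM_n$ is a lift together with a twist class of opers on it whose reduction has nilpotent $p$-curvature. In particular, $\cM=\varprojlim\cM_n$.

\subsection{The operation $\Phi$}\label{ss:Phi}

\subsubsection{Definition}
Let $E\in\cM$. The reduction of the crystal $F^*E$ contains the horizontal subbundle $F^*L$. Let $\Phi(E)\subset F^*E$ be its preimage. This is a crystal, and
\[
pF^*E\subset\Phi(E)\subset F^*E .
\]
The operation $\Phi$ commutes with twists.

\subsubsection{Local formulas}\label{sss:formulas}
Let $\sX:=c(E)$. We evaluate $\Phi(E)$ on an arbitrary lift $\sY$ to $W$. Locally choose a logarithmic morphism $\varphi:\sY\to\sX$ lifting $F$, and a frame on $\sX$. Then $\Phi(E)$ has the basis $f_1:=\varphi^*e_1$, $f_2:=p\,\varphi^*e_2$, and
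\begin{equation}\label{e:connection}
\nabla f_1=\zeta f_2,\qquad\nabla f_2=p^2\varphi^*(u)\,\zeta f_1,\qquad\mbox{where }\zeta:=p^{-1}\varphi^*(dt/t).
\end{equation}
Since $\det\Phi(E)=p\det F^*E$ and $u$ vanishes on $D$, the crystal $\Phi(E)$ satisfies (a).

Let us replace $\varphi$ by $\varphi'$ and keep the frame. Write $\nabla_\partial^{\,j}e_1=\alpha_je_1+\beta_je_2$. The functions $\alpha_j,\beta_j$ are universal polynomials over $\BZ$ in $u,\partial u,\ldots$, with $(\alpha_0,\beta_0)=(1,0)$ and $(\alpha_1,\beta_1)=(0,1)$. By \eqref{e:Taylor}, the new basis is
\begin{align*}
f_1'&=\sum_j\frac{(pw)^j}{j!}\bigl(\varphi^*(\alpha_j)f_1+p^{-1}\varphi^*(\beta_j)f_2\bigr),\\
f_2'&=\sum_j\frac{(pw)^j}{j!}\bigl(p\,\varphi^*(\alpha_{j+1})f_1+\varphi^*(\beta_{j+1})f_2\bigr).
\end{align*}
Since $p$ is odd, the numbers $p^{j-1}/j!$ tend to $0$ and lie in $p\BZ_p$ for $j\ge2$. Therefore
\begin{equation}\label{e:gluing}
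f_1'=f_1+wf_2+pA_1,\qquad f_2'=f_2+pA_2 ,
\end{equation}
where the coordinates of $A_1,A_2$ are universal $p$-adically convergent series over $\BZ_p$ in $w$ and the functions $\varphi^*(\partial^iu)$.

By \eqref{e:frames}--\eqref{e:gluing}, the reduction of $\Phi(E)$ is an extension of $F^*L$ by $F^*L^{-1}$. Its twist class depends only on $Y:=\sX\otimes W_2$, and we denote it by $\Phi_1(Y)$. Taking $\varphi^*t=t^p$, we find that its $p$-curvature $\psi:F^*\tau\to\EEnd\Phi_1(Y)$ is given by
\begin{equation}\label{e:p-curvature}
\psi(F^*\partial):\quad f_1\mapsto-f_2,\quad f_2\mapsto0 .
\end{equation}

\begin{prop}\label{p:variation}
Let $n\ge2$ and $E,E'\in\cM$. Suppose that $c(E)$ and $c(E')$ agree modulo $p^n$, and that $E\cong E'$ modulo $p^{n-1}$. Let $v_{\alpha\beta}$ be a cocycle representing the difference of $c(E')$ and $c(E)$ modulo $p^{n+1}$. Then $\Phi(E')/p^n$ is obtained by regluing $\Phi(E)/p^n$ along $1\pm p^{n-1}\psi(F^*v_{\alpha\beta})$.
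\end{prop}

\begin{proof}
Put $\sX:=c(E)$ and $\sX':=c(E')$. On a fine enough covering, choose isomorphisms $\iota_\alpha:\sX_\alpha\to\sX'_\alpha$ lifting the isomorphism modulo $p^n$, so that $\iota_\alpha^{-1}\iota_\beta\equiv1\pm p^nv_{\alpha\beta}$ modulo $p^{n+1}$. Choose Frobenius lifts $\varphi_\alpha:\sY_\alpha\to\sX_\alpha$ and frames for $E$ on $\sX_\alpha$. For $E'$ use the Frobenius lifts $\iota_\alpha\varphi_\alpha$ and the coordinates transported by $\iota_\alpha$. After rescaling the trivialization of $\det E'$, we can choose the frames for $E'$ congruent modulo $p^{n-1}$ to those for $E$. The functions $u$ then agree modulo $p^{n-1}$.

By \eqref{e:connection}, the connection matrices of $\Phi(E)$ and $\Phi(E')$ agree modulo $p^n$. Each transition matrix is the product of a change of Frobenius lift and a change of frame. The changes of frame agree modulo $p^n$ by \eqref{e:frames}. In the change of Frobenius lift, $w$ is replaced modulo $p^n$ by $w\pm p^{n-1}b^p$, where $v_{\alpha\beta}=b\,\partial$. So the terms $pA_1,pA_2$ of \eqref{e:gluing} do not change modulo $p^n$, and $f_1'$ changes by $\pm p^{n-1}b^pf_2$. It remains to compare with \eqref{e:p-curvature}.
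\end{proof}

\subsubsection{The notation $\Phi_n$}
Let $n\ge2$, let $Y$ be a lift to $W_{n+1}$, and let $E\in\cM_{n-1}$ satisfy $c(E)=Y\otimes W_{n-1}$. By \S\ref{sss:opers}, these data come from some $\tilde E\in\cM$. By Proposition~\ref{p:variation} with $v_{\alpha\beta}=0$, the twist class of $\Phi(\tilde E)/p^n$ depends only on $Y$ and $E$. We denote it by $\Phi_n(Y,E)$.

\subsection{Ordinary opers}
For an oper $P$ on $X$ with $p$-curvature $\psi$, let $h_P$ be the $p$-linear map
\[
H^1(X,\tau)\overset{F^*}\longrightarrow H^1(X,F^*\tau)\overset{\pi\circ\psi}\longrightarrow H^1(X,\tau).
\]

\begin{defin}\label{d:ordinary}
An oper $P$ on $X$ is \emph{ordinary} if $h_P$ is bijective and $P\sim\Phi_1(Y)$ for some lift $Y$ to $W_2$. The set of twist classes of ordinary opers is denoted by $S$.
\end{defin}

The lift $Y$ is unique. Indeed, $\psi$ determines the class in $H^1(X,F^*\tau)$ of the extension $\Phi_1(Y)$. By \eqref{e:gluing}, replacing $Y$ by $Y+v$ changes this class by $\pm F^*v$. Finally, $F^*$ is injective because $h_P$ is. We write $Y=Y(P)$.

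\subsubsection{Results of Mochizuki}\label{sss:Mochizuki}
An \emph{indigenous bundle} on a pointed stable curve is a $\BP^1$-bundle with a logarithmic connection, which has nilpotent residues at the marked points and a section with invertible Kodaira--Spencer map. On $X\otimes\bar k$ indigenous bundles are the same as twist classes of opers. The map $h_P$ makes sense for any indigenous bundle. We will use the following facts from \cite[Ch.~II, \S\S 1--3]{Mo1}.

(M1) The stack $\bar N_{g,r}$ of pointed stable curves with an indigenous bundle of nilpotent $p$-curvature is finite and flat of degree $p^{3g-3+r}$ over $\bar M_{g,r}\otimes\BF_p$.

(M2) This morphism is \'etale at $P$ if and only if $h_P$ is bijective.

(M3) On $X\otimes\bar k$, an oper $P$ with nilpotent $p$-curvature and bijective $h_P$ is a twist of $\Phi_1(Y)$ for some $Y$. (In the terminology of \cite{Mo1}, it is admissible and therefore comes from an FL-bundle.)

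In particular, $S$ is finite.

\subsection{Formulation of the result}
Let $T:S^\BZ\to S^\BZ$ be the shift, $(Ts)_i:=s_{i+1}$.

\begin{thm}\label{t:shift}
(i) For each $s\in S^\BZ$ there is a unique sequence $E_i\in\cM$, $i\in\BZ$, such that
\[
E_i/p\sim s_i\,,\qquad\Phi(E_i)\sim E_{i+1}\,.
\]
Writing $E_s:=E_0$, we have $\Phi(E_s)\sim E_{Ts}$.

(ii) The class of $E_s$ in $\cM_n$ depends only on the $s_i$ with $|i|<n$. It determines the $s_i$ with $-n/2<i<n$.

(iii) All symmetric powers of $E_s\otimes\BQ$ are absolutely irreducible. If $s\ne s'$, then $E_s\otimes\BQ$ is not isomorphic to a twist of $E_{s'}\otimes\BQ$, even after extending scalars.

(iv) The isocrystal $E_s\otimes\BQ$ is periodic if and only if $s$ is. More precisely, if $T^ns=s$, then $E_s\otimes\BQ$ is fixed by $(F^{2n})^*$, and even by $(F^n)^*$ if $g=0$.
\end{thm}

We will also need a one-sided version, which is proved at the same time.

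\begin{prop}\label{p:one-sided}
Fix a lift $\sX$ to $W$. For each sequence $s=(s_i)_{i\le0}$ in $S$ there is a unique sequence $E_i\in\cM$, $i\le0$, such that $E_i/p\sim s_i$, $\Phi(E_{i-1})\sim E_i$, and $c(E_0)=\sX$. The class of $E_0$ in $\cM_n$ depends only on the $s_i$ with $i>-n$, and it determines the $s_i$ with $i>-n/2$.
\end{prop}

\subsection{Proof of Theorem~\ref{t:shift}(i)}\label{ss:existence}
The idea is that the future determines the curve and the past determines the oper on it.

By a \emph{solution of level $n$} we mean a sequence of pairs $(Y_i,E_i)$, where $Y_i$ is a lift to $W_{n+1}$ and $E_i\in\cM_n$, such that
\[
c(E_i)=Y_i\otimes W_n\,,\qquad E_i/p\sim s_i\,,\qquad\Phi_n(Y_i,E_i/p^{n-1})\sim E_{i+1}\,.
\]
For $n=1$ the last condition reads $\Phi_1(Y_i)\sim s_{i+1}$. So there is exactly one solution of level $1$, namely $Y_i=Y(s_{i+1})$, $E_i=s_i$. It suffices to show that a solution $(Y_i,E_i)$ of level $n$ extends uniquely to a solution $(Y_i',E_i')$ of level $n+1$.

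Let $Y'$ be any extension of $Y_i$ to $W_{n+2}$. Then $\Phi_{n+1}(Y',E_i)$ is an element of $\cM_{n+1}$ lifting $E_{i+1}$. So $c(\Phi_{n+1}(Y',E_i))$ is an extension of $Y_{i+1}\otimes W_n$ to $W_{n+1}$. By Proposition~\ref{p:variation} and Lemma~\ref{l:curve}(ii), replacing $Y'$ by $Y'+v$ changes this extension by $\pm h_P(v)$, where $P=s_{i+1}$. Since $h_P$ is bijective, there is exactly one $Y_i'$ such that
\[
c(\Phi_{n+1}(Y_i',E_i))=Y_{i+1}\,.
\]
This equality is necessary for a solution of level $n+1$, and so is the formula $E_{i+1}':=\Phi_{n+1}(Y_i',E_i)$. Together they define such a solution. \qed

\medskip

The same argument gives existence and uniqueness in Proposition~\ref{p:one-sided}. The only difference is that $Y_0$ is prescribed at each level.

\subsection{Proof of Theorem~\ref{t:shift}(ii)--(iv)}

\begin{lem}\label{l:descent}
Let $H$ be a crystal over $W$ and let $n\ge2$. Every horizontal section of $F^*H/p^n$ is congruent modulo $p^{n-1}$ to $F^*h$ for a unique horizontal section $h$ of $H/p^{n-1}$.
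\end{lem}

\begin{proof}
Uniqueness is clear, so we can work on a chart with the Frobenius lift $\varphi^*t=t^p$. A section of $\varphi^*H$ can be written uniquely as $\sum_{j=0}^{p-1}t^j\varphi^*h_j$, and
\[
\nabla_\partial(t^j\varphi^*h_j)=t^j\varphi^*\bigl((j+p\nabla_\partial)h_j\bigr).
\]
The operator $j+p\nabla_\partial$ is invertible for $0<j<p$. So if the section is horizontal modulo $p^n$, then $h_j\equiv0$ modulo $p^n$ for $j>0$, and $\nabla h_0\equiv0$ modulo $p^{n-1}$.
\end{proof}

\begin{lem}\label{l:backward}
Let $E,E'\in\cM$ and $n\ge3$. If $\Phi(E)\sim\Phi(E')$ modulo $p^n$, then $E\sim E'$ modulo $p^{n-2}$.
\end{lem}

\begin{proof}
After twisting $E'$, we have an isomorphism $\gamma:\Phi(E)/p^n\to\Phi(E')/p^n$. Let $G$ be the composition
\[
F^*E/p^n\overset{p}\longrightarrow\Phi(E)/p^n\overset{\gamma}\longrightarrow\Phi(E')/p^n\to F^*E'/p^n .
\]
By Lemma~\ref{l:descent}, $G\equiv F^*h$ modulo $p^{n-1}$ for some horizontal $h:E/p^{n-1}\to E'/p^{n-1}$. In the notation of \S\ref{sss:formulas},
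\[
G(\varphi^*e_1)=p\gamma(f_1),\qquad G(\varphi^*e_2)=\gamma(f_2).
\]
The first formula shows that the reduction of $h$ modulo $p$ kills $L$. By Lemma~\ref{l:stable}(i), this reduction is zero. So $h=ph'$ for a horizontal map $h':E/p^{n-2}\to E'/p^{n-2}$.

If $h'$ were zero modulo $p$, the second formula would give $\gamma(f_2)\in p^2F^*E'\subset p\Phi(E')$. This is impossible because $\gamma$ is an isomorphism. So $h'$ is an isomorphism by Lemma~\ref{l:stable}(i).
\end{proof}

\subsubsection{Proof of (ii)}
In \S\ref{ss:existence}, $Y_i'$ was constructed from $Y_i,E_i,Y_{i+1}$, and $E'_{i+1}$ from $Y_i',E_i$. By induction on $n$, in the solution of level $n$ the crystal $E_i$ depends only on the $s_j$ with $i-n<j<i+n$, and $Y_i$ only on those with $i-n<j\le i+n$. This proves the first assertion.

Conversely, $E_i/p^n$ determines $E_{i+1}/p^{n-1}$ by \S\ref{ss:Phi}, and it determines $E_{i-1}/p^{n-2}$ by Lemma~\ref{l:backward}. Iterating, we get the second assertion. The same arguments finish the proof of Proposition~\ref{p:one-sided}.

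\subsubsection{End of the proof}
The first part of (iii) follows from Lemma~\ref{l:stable}(ii). Spaces of morphisms commute with extension of scalars, so for the second part consider a nonzero morphism from $E_s\otimes\BQ$ to a twist of $E_{s'}\otimes\BQ$. Multiplying it by a power of $p$, we get a morphism of crystals which is nonzero modulo $p$. It is an isomorphism by Lemma~\ref{l:stable}(i). So $s=s'$ by (ii).

By (i), $(F^n)^*E_s\otimes\BQ\cong(E_{T^ns}\otimes\eta)\otimes\BQ$ for some $\eta\in\Pic(X)[2]$. Now (iv) follows from (iii) and the isomorphism $F^*\eta\cong\eta$. \qed

\section{The projective line with four marked points}

In this section $X=\BP^1$ and $D=\{0,1,\lambda,\infty\}$. There are no nontrivial twists.

\subsection{A class of equations}\label{ss:Heun}

\subsubsection{The opers $\cH_B$}
Let $R(x):=x(x-1)(x-\lambda)$, where $\lambda$ is in $k$ or in $W$. Putting $z:=Ry'$, we rewrite \eqref{e:Heun} as
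\[
y'=z/R,\qquad z'=(B-x)y .
\]
This is a logarithmic connection on $\cO^2_{\BA^1}$ with trace $0$ and nilpotent residues. Extend the bundle to $\BP^1$ using the fiber coordinates $(xy,\,z/x)$ at infinity. The residue at infinity is then, up to sign, the nilpotent matrix $\left(\begin{smallmatrix}1&1\\-1&-1\end{smallmatrix}\right)$. We get an oper $\cH_B$, whose line subbundle is given by $y=0$. The module $H^0(\omega^{\otimes2}(-D))$ is generated by $(dx)^2/R$, so every oper is isomorphic to $\cH_B$ for a unique $B$.

\subsubsection{Good values of $\lambda$}
The operator $Ay:=(Ry')'+xy$ satisfies
\begin{equation}\label{e:tridiagonal}
Ax^j=(j+1)^2x^{j+1}-(1+\lambda)j(j+1)x^j+\lambda j^2x^{j-1}.
\end{equation}
In characteristic $p$ it preserves the space of polynomials of degree $<p$. We say that $\lambda\in k\setminus\{0,1\}$ is \emph{good over $k$} if $A$ has $p$ distinct eigenvalues on this space, and all of them lie in $k$.

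\begin{ex}
For $p=3$ the eigenvalues are $0,1,\lambda$. So every $\lambda\in k\setminus\{0,1\}$ is good over $k$.
\end{ex}

\begin{lem}\label{l:good}
(i) All but finitely many $\lambda\in\bar\BF_p$ are good over some finite field.

(ii) If $\lambda$ is good over $k$, then $S$ consists of the $p$ opers $\cH_B$, where $B$ is an eigenvalue of $A$ on polynomials of degree $<p$.
\end{lem}

\begin{proof}
(i) Write $\lambda=\mu^2$ and $\varepsilon_j:=\mu^{-j}x^j$ for $0\le j<p$. Then
\[
A\varepsilon_j=\mu(j+1)^2\varepsilon_{j+1}-(1+\mu^2)j(j+1)\varepsilon_j+\mu j^2\varepsilon_{j-1}\,.
\]
This matrix makes sense for all $\mu$, and it commutes with the involution $\varepsilon_j\mapsto\varepsilon_{p-1-j}$. For $\mu=0$ it has simple spectrum on each of the two eigenspaces of the involution, because the numbers $j(j+1)$, $0\le j\le(p-1)/2$, are distinct modulo $p$. So the same is true for all but finitely many $\mu$. For $\mu\ne0$ the matrix is tridiagonal with nonzero subdiagonal entries, so its eigenspaces are one-dimensional. Therefore the two spectra are disjoint.

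(ii) If $B$ is an eigenvalue, then $\cH_B$ has a nonzero horizontal section over $\BA^1$. So its $p$-curvature, which is traceless, is nilpotent. We get $p$ distinct points in a fiber of $\bar N_{0,4}\to\bar M_{0,4}\otimes\BF_p$. By (M1), there are no other points and the fiber is reduced. By (M2) and (M3), our $p$ opers become ordinary over $\bar k$. The lift $Y(\cH_B)$ is unique, so it is Galois-invariant and comes from $W_2(k)$. By Lemma~\ref{l:stable}(i), the isomorphism $\cH_B\cong\Phi_1(Y(\cH_B))$ also exists over $k$.
\end{proof}

\subsection{Local systems}
Let $U:=\BP^1\setminus D$ and $q:=|k|$. Let $\BF_Q$ be a finite extension of $k$, with $Q=p^n$. Let $K_Q:=W(\BF_Q)[1/p]$, viewed as a subfield of $\bar\BQ_p$, and let $\sigma_q$ be the Frobenius automorphism of $K_Q$ over $K$.

Let $\Lambda_Q$ be the set of isomorphism classes of geometrically irreducible rank $2$ lisse $\bar\BQ_\ell$-sheaves on $U\otimes\BF_Q$ with determinant $\bar\BQ_\ell(-1)$ and unipotent local monodromy. The group $\{\pm1\}$ acts on $\Lambda_Q$ by the constant quadratic twist. For $V\in\Lambda_Q$ and $x\in U(\bar k)$, let $a_x(V)$ be the Frobenius trace at the corresponding closed point of $U\otimes\BF_Q$. These traces generate a number field \cite[Thm.~VII.6]{La}.

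\begin{thm}\label{t:local systems}
Let $\lambda$ be good over $k$, and let $\iota:\bar\BQ_\ell\to\bar\BQ_p$ be any field isomorphism.

(i) Passing from $E_s\otimes\BQ$ to its $\ell$-adic companion with respect to $\iota$ gives a bijection
\[
\{s\in S^\BZ\,|\,T^ns=s\}\to\Lambda_Q/\{\pm1\}.
\]

(ii) For all $V\in\Lambda_Q$ and $x\in U(\bar k)$ one has $\iota a_x(V)\in K_Q$ and $\sigma_q(\iota a_x(V))=\iota a_{x^q}(V)$.
\end{thm}

Every embedding of a number field $\subset\bar\BQ_\ell$ into $\bar\BQ_p$ extends to some $\iota$. So (ii) shows that $p$ is unramified in the trace field of $V$, with residue degrees dividing $n$, and that \eqref{e:reciprocity} holds at every place above $p$.

\subsubsection{What we use}\label{sss:companions}
A logarithmic isocrystal on $(X,D)$ with nilpotent residues and a Frobenius structure restricts to an overconvergent $F$-isocrystal on $U$. The restriction is fully faithful on the underlying isocrystals \cite[Thm.~6.4.5]{Ke1}.

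On a curve over a finite field, matching the Frobenius polynomials via $\iota$ gives a bijection between irreducible overconvergent $F$-isocrystals and irreducible lisse $\bar\BQ_\ell$-sheaves, both with determinant of finite order \cite{La,Ab}. Twisting by a square root of $Q$ gives the same for determinant $\bar\BQ_\ell(-1)$. This bijection preserves unipotence of local monodromy \cite[\S 2.4]{Ke2}.

Finally, exactly $Q$ irreducible rank $2$ local systems on $U\otimes\bar k$ have nontrivial unipotent monodromy at all four points and are fixed by the Frobenius of $\BF_Q$, see \cite[\S 7]{DF}.

\subsubsection{Proof of Theorem~\ref{t:local systems}}
Let $T^ns=s$. Theorem~\ref{t:shift}(iv) gives an isomorphism
\[
\phi_s:(F^n)^*E_s\otimes\BQ\to E_s\otimes\BQ ,
\]
which is $K$-linear because $k\subset\BF_Q$. Its determinant is a constant. On the fiber at a marked point, $\phi_s$ conjugates the nonzero nilpotent residue $N$ into $Q^{\pm1}N$. So its eigenvalues on this fiber are $b$ and $Qb$ for some $b\in K^\times$. Dividing $\phi_s$ by $b$, we arrange that $\det\phi_s=Q$. This determines $\phi_s$ up to sign.

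The pair $(E_s\otimes\BQ,\phi_s)$ defines an overconvergent $F$-isocrystal on $U\otimes\BF_Q$ with coefficients in $K_Q$. So its Frobenius traces lie in $K_Q$. The pair is defined over $k$, so its fiber at $x^q$ is the $q$-Frobenius twist of its fiber at $x$. Hence the traces satisfy \eqref{e:reciprocity}. Thus (ii) follows from (i).

Let $V_s$ be the companion. By Theorem~\ref{t:shift}(iii), it remains irreducible over every finite extension of $\BF_Q$. So it is geometrically irreducible, and $V_s\in\Lambda_Q$. If $V_s$ and $V_{s'}$ differ by a constant twist, then $E_s\otimes\BQ$ and $E_{s'}\otimes\BQ$ become isomorphic over $\bar\BQ_p$, so $s=s'$. Therefore the map in (i) is injective. Its source has $p^n=Q$ elements by Lemma~\ref{l:good}(ii).

Now let $V\in\Lambda_Q$, and let $j:U\hookrightarrow\BP^1$ be the inclusion. Geometric irreducibility gives $\chi(\BP^1_{\bar k},j_*V)\le0$. This Euler characteristic equals $-4$ plus the sum of the dimensions of the inertia invariants at the four points. So the local monodromy is nontrivial at each of them. Two elements of $\Lambda_Q$ with isomorphic restrictions to $U\otimes\bar k$ differ by a constant twist with trivial square. By \S\ref{sss:companions}, we get $|\Lambda_Q/\{\pm1\}|\le Q$. So the map in (i) is bijective. \qed

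\subsection{Dwork's problem}
Let $\lambda\in W$, and let $y_B=\sum_na_n(B)x^n$ be the solution of \eqref{e:Heun} with $a_0=1$. By \eqref{e:tridiagonal},
\[
\lambda(n+1)^2a_{n+1}=\bigl(B+(1+\lambda)n(n+1)\bigr)a_n-n^2a_{n-1}\,.
\]
So $a_n$ is a polynomial in $B$ of degree $n$ with leading coefficient $\lambda^{-n}(n!)^{-2}$. We normalize the valuation on $\BC_p$ by $\ord p=1$.

\begin{thm}\label{t:Dwork}
Suppose that the reduction of $\lambda$ is good over $k$. There is a map $\beta:\BZ_p\to W$ such that
\begin{equation}\label{e:isometry}
\ord(\beta(m)-\beta(m'))=2\ord(m-m')
\end{equation}
and such that the following properties of $B\in\BC_p$ are equivalent:

(i) $B\in\beta(\BZ_p)$;

(ii) $y_B\in W[[x]]$;

(iii) $y_B$ converges in the open unit disc.
\end{thm}

It is clear that (ii) implies (iii). The rest of the proof is given in \S\ref{sss:beta}--\ref{sss:divergence}.

\subsubsection{Construction of $\beta$}\label{sss:beta}
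Number the elements of $S$ by $0,\ldots,p-1$. Identify a sequence $(s_i)_{i\le0}$ with $m=\sum_{j\ge0}s_{-j}\,p^j\in\BZ_p$. Apply Proposition~\ref{p:one-sided} to the lift defined by $\lambda$. Then $E_0$ is an oper on this lift, so $E_0\cong\cH_{\beta(m)}$ for a unique $\beta(m)\in W$. By the same proposition, $\beta$ is continuous, and $\beta(m)$ modulo $p^{2j+1}$ determines $m$ modulo $p^{j+1}$. In other words,
\begin{equation}\label{e:inequality}
\ord(\beta(m)-\beta(m'))\le2\ord(m-m').
\end{equation}

\subsubsection{Proof that (i) implies (ii)}
Each curve $c(E_i)$ is $\BP^1$ with $0$ as one of its marked points. Restrict $E_i$ to the formal neighborhood of this point, and choose a frame with $t=x$ (rescaling the trivialization of $\det E_i$ if necessary). The residue is nilpotent and kills $e_2$. So over $K[[x]]$ there is a unique horizontal section $v_i=b_1e_1+b_2e_2$ with $b_1(0)=0$ and $b_2(0)=1$. Let $N_i\in\{1,2,\ldots,\infty\}$ be the first degree in which $v_i$ has a nonintegral coefficient. This number can be computed in any basis of $E_i$ over $W[[x]]$.

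Evaluate $\Phi(E_i)$ on $c(E_{i+1})$ using the Frobenius lift $\varphi^*x=x^p$. The section
\[
p\,\varphi^*v_i=p\,\varphi^*(b_1)f_1+\varphi^*(b_2)f_2
\]
is horizontal and has value $f_2$ at $x=0$. So it equals $v_{i+1}$ up to a unit of $W$. Hence $N_{i+1}\ge pN_i$ for all $i<0$, and $N_0=\infty$. For $B=\beta(m)$ the section $v_0$ equals $(y_B,Ry_B')$ up to a unit of $W$. So $y_B\in W[[x]]$.

\subsubsection{Interpolation}\label{sss:interpolation}
We now know that the matrix $M_n:=(a_i(\beta(m)))_{0\le i,m\le n}$ has entries in $W$. By Vandermonde's formula,
\[
\det M_n=\prod_{0\le m<m'\le n}(\beta(m')-\beta(m))\cdot\prod_{i=0}^n\lambda^{-i}(i!)^{-2}.
\]
Since $\prod_{m<m'}(m'-m)=\prod_ii!$, the inequalities \eqref{e:inequality} give $\ord\det M_n\le0$. Therefore $M_n$ is invertible over $W$, and \eqref{e:inequality} is an equality for all integers $m,m'\ge0$. By continuity, we get \eqref{e:isometry}.

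Consider the polynomial
\[
P_n(B):=(n!)^{-2}\prod_{m=0}^{n-1}(B-\beta(m)).
\]
It vanishes at $\beta(0),\ldots,\beta(n-1)$, and its value at $\beta(n)$ is a unit by \eqref{e:isometry}. Since $M_n$ is invertible, $P_n$ is a $W$-linear combination of $a_0,\ldots,a_n$. So for every $B\in\BC_p$ one has
\begin{equation}\label{e:lower bound}
\min_{i\le n}\ord a_i(B)\le\ord P_n(B).
\end{equation}

\subsubsection{Proof that (iii) implies (i)}\label{sss:divergence}
Suppose that $B\notin\beta(\BZ_p)$. By compactness, the function $m\mapsto\ord(B-\beta(m))$ attains a finite maximum $\delta$ at some $m_0\in\BZ_p$. By \eqref{e:isometry},
\[
\ord(B-\beta(m))=\min\bigl(\delta,\,2\ord(m-m_0)\bigr).
\]
Choose an integer $e\ge0$ with $\delta\le2e$. Let $n=p^N$ with $N>e$. Then
\[
\sum_{m=0}^{n-1}\ord(B-\beta(m))\le2n\sum_{j=1}^ep^{-j},\qquad\ord (n!)^2=2n\sum_{j=1}^Np^{-j}.
\]
So $\ord P_n(B)\le-2p^{-e-1}n$. On the other hand, if $y_B$ converges in the open unit disc, then $\min_{i\le n}\ord a_i(B)=o(n)$. This contradicts \eqref{e:lower bound}. \qed

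\section{Projective curves}

\subsection{Formulation of the result}
We now take $D=\emptyset$.

\begin{thm}\label{t:projective}
For each $g\ge2$ there is a dense open substack of $M_g\otimes\BF_p$ such that the following holds for every curve $X$ over $k$ belonging to it, after replacing $k$ by a finite extension.

(i) For every $n\ge1$, the category $\Isoc(X)$ contains at least $p^{(g-1)n}$ pairwise nonisomorphic objects of rank $2$ which have Tannaka group $SL_2$ and are fixed by $(F^{2n})^*$.

(ii) These objects can be chosen so that none of them is isolated. That is, each has the form $E\otimes\BQ$ for a locally free crystal $E$, and for every $N$ there is a crystal $E'$ such that $E'/p^N\cong E/p^N$, while $E'\otimes\BQ$ is periodic, absolutely irreducible, and not isomorphic to $E\otimes\BQ$.
\end{thm}

The extension of $k$ does not depend on $n$ or $N$. The theorem will follow from Theorem~\ref{t:shift} once we have enough ordinary opers.

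\subsection{Ordinary opers on a general curve}

\begin{lem}\label{l:many}
Over a dense open substack of $M_g\otimes\BF_p$, each geometric fiber of $\bar N_{g,0}$ has at least $p^{g-1}$ points $P$ such that $h_P$ is bijective.
\end{lem}

\begin{proof}
By (M1) and (M2), the locus where $h_P$ is bijective is separated, quasi-finite, and \'etale over $\bar M_g\otimes\BF_p$. So the number of its points in a geometric fiber is lower semicontinuous. Since $\bar M_g\otimes\BF_p$ is irreducible, it suffices to find one stable curve $X_0$ over $\bar\BF_p$ with $p^{g-1}$ such points.

Choose a connected graph with $g-1$ vertices, all of valence $4$. It has $2g-2$ edges, so its first Betti number is $g$. Let $X_0$ be a stable curve with this dual graph, whose normalized components $X_\nu$ are copies of $(\BP^1;0,1,\lambda,\infty)$ for a good $\lambda$. By Lemma~\ref{l:good}, such a $\lambda$ exists, and there are $p^{g-1}$ ways to choose an ordinary oper $P_\nu$ on each $X_\nu$.

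The group $PGL_2$ acts simply transitively on the pairs consisting of a nonzero nilpotent element of its Lie algebra and a point of $\BP^1$ not fixed by this element. So at each node there is a unique identification of the fibers of the two projectivized opers which matches the distinguished sections and makes the residues opposite. We get an indigenous bundle $P$ on $X_0$ with nilpotent $p$-curvature.

It remains to check that $h_P$ is bijective. Let $\tau$ be the inverse of the dualizing sheaf of $X_0$. Its pullback to $X_\nu$ is the logarithmic tangent sheaf $\tau_\nu$, which has no global sections. So we have an exact sequence
\[
0\to\bigoplus_{\text{nodes } x}\tau|_x\to H^1(X_0,\tau)\to\bigoplus_\nu H^1(X_\nu,\tau_\nu)\to0 .
\]
The map $h_P$ comes from the $p$-linear map of sheaves $v\mapsto\pi\psi(F^*v)$, so it acts on this sequence. On the last term it is the direct sum of the bijections $h_{P_\nu}$. At a node, let $N$ be the residue along one of the branches. The $p$-curvature there is $N^p-N=-N$, and $\pi(N)\ne0$ because the Kodaira--Spencer map is invertible. So $h_P$ is bijective on the first term as well.
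\end{proof}

\subsection{Proof of Theorem~\ref{t:projective}}
Let $X$ belong to the open substack of Lemma~\ref{l:many}. By (M3), after a finite extension of $k$ the sheaf $\omega$ has a square root and $|S|\ge p^{g-1}$. We can also assume that $X(k)\ne\emptyset$, so that $\Isoc(X)$ has a fiber functor over $K$.

There are $|S|^n$ sequences $s$ with $T^ns=s$. By Theorem~\ref{t:shift}(iii)--(iv), the corresponding isocrystals $E_s\otimes\BQ$ are pairwise nonisomorphic and fixed by $(F^{2n})^*$. The Tannaka group of $E_s\otimes\BQ$ is a closed subgroup of $SL_2$ acting absolutely irreducibly on all symmetric powers of the standard representation. So it equals $SL_2$. This proves (i).

Since $|S|\ge2$, for each such $s$ and each $N$ there is a periodic sequence $s'\ne s$ with $s_i'=s_i$ for $|i|<N$. By Theorem~\ref{t:shift}(ii), some twist $E'$ of $E_{s'}$ is isomorphic to $E_s$ modulo $p^N$. By Theorem~\ref{t:shift}(iii)--(iv), it has the other properties required in (ii). \qed

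\begin{thebibliography}{LSYZ}

\bibitem[Ab]{Ab} T.~Abe, \textit{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. {\bf 31} (2018), 921--1057.

\bibitem[Be]{Be} F.~Beukers, \textit{On Dwork's accessory parameter problem}, Math. Z. {\bf 241} (2002), 425--444.

\bibitem[Bh]{Bh} M.~Bhargava, \textit{$P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings}, J. Reine Angew. Math. {\bf 490} (1997), 101--127.

\bibitem[De]{De} P.~Deligne, \textit{Comptage de faisceaux $l$-adiques}, Ast\'erisque {\bf 369} (2015), 285--312.

\bibitem[DF]{DF} P.~Deligne and Y.~Flicker, \textit{Counting local systems with principal unipotent local monodromy}, Ann. of Math. {\bf 178} (2013), 921--982.

\bibitem[Dr]{Dr} V.~Drinfeld, \textit{A stacky approach to crystals}, arXiv:1810.11853.

\bibitem[Dw]{Dw} B.~Dwork, \textit{Differential operators with nilpotent $p$-curvature}, Amer. J. Math. {\bf 112} (1990), 749--786.

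\bibitem[EG]{EG} H.~Esnault and M.~Groechenig, \textit{Cristallinity of rigid flat connections revisited}, preprint, 2023.

\bibitem[Ka]{Ka} K.~Kato, \textit{Logarithmic structures of Fontaine--Illusie}. In: Algebraic analysis, geometry, and number theory, 191--224, Johns Hopkins Univ. Press, Baltimore, 1989.

\bibitem[Ke1]{Ke1} K.~S.~Kedlaya, \textit{Semistable reduction for overconvergent $F$-isocrystals I: Unipotence and logarithmic extensions}, Compos. Math. {\bf 143} (2007), 1164--1212.

\bibitem[Ke2]{Ke2} K.~S.~Kedlaya, \textit{\'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique {\bf 6} (2022).

\bibitem[Ko]{Ko} M.~Kontsevich, \textit{Notes on motives in finite characteristic}. In: Algebra, arithmetic, and geometry, Vol.~II, 213--247, Progr. Math. {\bf 270}, Birkh\"auser, Boston, 2009.

\bibitem[La]{La} L.~Lafforgue, \textit{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. {\bf 147} (2002), 1--241.

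\bibitem[LSYZ]{LSYZ} G.~Lan, M.~Sheng, Y.~Yang, and K.~Zuo, \textit{Uniformization of $p$-adic curves via Higgs--de Rham flows}, J. Reine Angew. Math. {\bf 747} (2019), 63--108.

\bibitem[Lef]{Lef} \textit{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.

\bibitem[Li]{Li} D.~Litt, \textit{Arithmetic representations of fundamental groups, II: Finiteness}, Duke Math. J. {\bf 170} (2021), 1851--1897.

\bibitem[Mo1]{Mo1} S.~Mochizuki, \textit{A theory of ordinary $p$-adic curves}, Publ. Res. Inst. Math. Sci. {\bf 32} (1996), 957--1152.

\bibitem[Mo2]{Mo2} S.~Mochizuki, \textit{Foundations of $p$-adic Teichm\"uller theory}, AMS/IP Stud. Adv. Math. {\bf 11}, Amer. Math. Soc., Providence, 1999.

\bibitem[OS]{OS} G.~Oh and K.~Shimizu, \textit{Moduli stacks of crystals and isocrystals}, arXiv:2504.14801.

\end{thebibliography}

\end{document}
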